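\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\renewcommand{\Re}{\mathrm{Re}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\begin{document}

\title{The nonlinear Schr\"odinger equation:\\ solitons that breathe forever}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent In every dimension we construct a smooth focusing nonlinearity, equal to
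zero near the origin, for which the nonlinear Schr\"odinger equation has a
\emph{breather}: an exponentially localized solution with
\[
|\psi(t+T,x)|=|\psi(t,x)|,\qquad \partial_t|\psi|^2\not\equiv0 .
\]
For nonlinearities of any prescribed finite smoothness, we obtain breathers which
accumulate at a positive, orbitally stable solitary wave. Hence, for general
nonlinearities, orbital stability does not imply asymptotic stability, and resolution
into solitary waves and radiation fails.
\end{abstract}

\tableofcontents

\section{Introduction}

A \emph{solitary wave} is a localized solution which moves without changing its
shape, and it is called a \emph{soliton} when it is orbitally stable. A perturbed
soliton keeps together, but it vibrates. The picture of solitons as particles
includes the expectation that these vibrations are radiated away, so that solitary
waves are the only permanent localized objects.

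Consider the equation
\begin{equation}\label{nse}
i\frac{\partial\psi}{\partial t}=-\frac12\Delta\psi+\frac12W'(|\psi|)\frac{\psi}{|\psi|},
\qquad x\in\R^N,\ N\ge1 .
\end{equation}
Its solitary waves are the solutions $e^{i(\mathbf v\cdot x-Et)}\phi(x-\mathbf vt)$,
$\phi\in H^1$. Benci, Ghimenti and Micheletti \cite{BGM} proved that, in a suitable
scaling and in a confining external potential, the barycenter of a perturbed ground
state obeys Newton's law with an error which is small for all times. Their theorem
holds for every $W\in C^3$ such that
\begin{gather}
W(0)=W'(0)=W''(0)=0,\tag{$W_0$}\\
|W''(s)|\le c\,(s^{q-2}+s^{p-2})\quad\text{with }2<q\le p<2^*,\tag{$W_1$}\\
W(s)\ge-c\,s^{p_*}\quad\text{for large }s,\text{ with }2<p_*<2+4/N,\tag{$W_2$}\\
W(s_0)<0\quad\text{for some }s_0.\tag{$W_3$}
\end{gather}
It leaves open what happens to the perturbation. The purpose of this paper is to
show that, in this class, the vibrations of a soliton can last forever, even with
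no potential to confine the radiation.

We write $W'(s)=-sf(s^2)$, and all our examples have the following properties:
\begin{description}
\item (i) $f$ is nondecreasing and not identically zero;
\item (ii) $f=0$ near $0$, and $f$ is constant near $+\infty$.
\end{description}
For $f\in C^2$ these imply $(W_0)$--$(W_3)$, and the Cauchy problem is globally well
posed in $H^1$. By a \emph{breather} we mean a solution of (\ref{nse}) of the form
\begin{equation}\label{br}
\psi(t,x)=e^{i\omega t/2}u(\lambda t/2,x),\qquad \omega,\lambda>0,
\end{equation}
where $u(\tau,x)$ is smooth, $2\pi$-periodic in $\tau$, radial in $x$, exponentially
decaying with all its derivatives, and $|u(\tau,0)|$ is not constant.

The main results are the next two theorems.

\begin{theorem}\label{teo1}
For every $N\ge1$ there is $f\in C^\infty$ satisfying (i) and (ii) such that
(\ref{nse}) has a breather.
\end{theorem}

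\begin{theorem}\label{teo2}
For every $N\ge1$ and every integer $\ell\ge2$ there is $f\in C^\ell$, smooth except
at one point and satisfying (i) and (ii), such that (\ref{nse}) has a solitary wave
$e^{i\omega t/2}U(x)$, with $U$ positive and radial, which is orbitally stable in
$H^1(\R^N)$, and a sequence of breathers $\psi_j$ with
\[
\sup_{t\in\R}\ \inf_{\theta\in\R}\|\psi_j(t)-e^{i\theta}U\|_{H^1}\to0
\quad\text{as }j\to\infty .
\]
\end{theorem}

\begin{cor}\label{cor1}
Let $\psi$ be one of these breathers. Along no sequence $t_n\to\infty$ can one write
$\psi(t_n)$ as a finite sum
\[
\psi(t_n)=\sum_{j}e^{i\theta_{j,n}}\phi_j(\cdot-x_{j,n})+r_n ,
\]
where the $\phi_j$ are initial data of solitary waves,
$|x_{j,n}-x_{l,n}|\to\infty$ for $j\ne l$, and $r_n\rightharpoonup0$ in $H^1$. In
particular, resolution into solitary waves and a free wave fails for the equation of
Theorem \ref{teo1}, and the soliton of Theorem \ref{teo2} is not asymptotically
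stable.
\end{cor}

Some comments on these statements are in order.

\begin{rem}
By (ii) the equation is linear at small amplitude. So the breathers have nothing to
do with small solitons or long range effects. All their sufficiently high positive
harmonics have frequencies in the continuous spectrum, and none of them radiates.
\end{rem}

\begin{rem}
The nonlinearity is part of the construction. Theorem \ref{main} starts from any
soliton with a suitable internal mode and produces a breather by changing $f$
slightly, on an arbitrarily short interval. Nothing is claimed about pure powers or
generic nonlinearities. What the results show is that a proof of soliton resolution,
or of the asymptotic stability of all stable solitons, needs more than smoothness,
monotonicity and growth conditions. I do not know whether $\ell=\infty$ is possible
in Theorem \ref{teo2}.
\end{rem}

\begin{rem}
Apply to a breather the scaling of \cite{BGM} and pass to a uniformly accelerated
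frame. This gives, for every value of the semiclassical parameter and every affine
potential $V$, a concentrated solution whose barycenter satisfies
$\ddot q=-\nabla V$ exactly and whose shape oscillates periodically for all times.
\end{rem}

To my knowledge these are the first breathers for an equation of the form
(\ref{nse}) with $N\ge2$ and $W$ regular at zero. Two explicit examples are
classical. One is the cubic equation on the line \cite{SY}, which is integrable. The
other is the logarithmic equation \cite{BM,Fe}, where $f$ is singular at zero and the
linearized problem has no continuous spectrum. The Gaussian soliton of the second
example serves below as a model with a computable spectrum.

Most earlier work goes in the opposite direction. Sigal \cite{Si} showed that periodic
and quasiperiodic solutions are destroyed by generic perturbations, through a
nonlinear Fermi golden rule. Asymptotic stability in the presence of internal modes is
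proved, when such a rule holds, in \cite{BP,GS,Cu} among many other papers. For
general radial solutions in dimension $N\ge5$, Tao \cite{Tao} obtained a compact
attractor, which is expected to consist of solitary waves; for recent work on weak
forms of soliton resolution see \cite{HJW}. Comech \cite{Co} proved, for a class of
algebraic nonlinearities, that solutions with compact time spectrum are solitary
waves. For Klein--Gordon equations, the rigidity of the sine-Gordon breathers is
studied in \cite{De,BMW}, and breathers were constructed in \cite{BCLS} in a periodic
medium whose spectral gaps contain the harmonics. Recently Chen, Holmer and Shen
\cite{CHS} disproved the fixed-profile form of soliton resolution for the critical
wave equation in dimension five, using incoming radiation to move a solution along a
family of solitons. Here the medium is homogeneous, there is no radiation, and the
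solution does not approach any solitary wave.

The proof is a Nash--Moser iteration with a loss of derivatives proportional to the
regularity. The fact that a factor smaller than $2$ can be afforded is due to
{\L}ojasiewicz and Zehnder \cite{LZ}. The idea of treating part of the equation as an
unknown goes back to Moser's modifying terms \cite{Mo}.

\subsection{Notations}

We put $\T=\R/2\pi\mathbb Z$, $y=|x|^2$, $z=(1+y)^{1/2}$, $c=\cos\tau$ and
$\nu=N/2$. The Dirac mass at $x=0$ is $\delta$, and $G_k$ is the kernel of
$(k^2-\Delta)^{-1}$. For $N=1$, radial means even. Nonlinearities are extended by zero
to negative arguments.

A function is \emph{reversible} if $u(-\tau,x)=\overline{u(\tau,x)}$, that is, if the
coefficients in $u=\sum_n u_n(x)e^{-in\tau}$ are real. By Whitney's theorem on even
functions, the smooth radial reversible functions are those of the form
$u=u_{\rm e}(c,z)+i\sin\tau\,u_{\rm o}(c,z)$, with $u_{\rm e},u_{\rm o}$ real and smooth
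on $[-1,1]\times[1,\infty)$. For a number $\gamma>0$, fixed in (\ref{gamma}), $\cA$ is
the space of such functions for which all the norms
\[
|u|_k=\|e^{\gamma z}u_{\rm e}\|_{C^k}+\|e^{\gamma z}u_{\rm o}\|_{C^k}
\]
are finite. Note that these norms count derivatives in $c$, not in $\tau$. For a
function of one variable, $|g|_k=\|g\|_{C^k}$.

The constants in $\lesssim$ and $O(\cdot)$ may depend on the number of derivatives
involved. They never depend on the parameters $a$ and $M$ introduced below.

\section{General features of the problem}

\subsection{Periodic solutions and the linearized equation}

The function (\ref{br}) solves (\ref{nse}) if and only if
\begin{equation}\label{F}
\cF(u,f):=Pu+f(|u|^2)u=0,\qquad P=i\lambda\partial_\tau+\Delta-\omega .
\end{equation}
We look for radial reversible solutions. On the $n$-th Fourier coefficient $P$ acts as
$\Delta+n\lambda-\omega$. The linearization of $\cF$ with respect to $u$ is
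\[
L=P+\cV,\qquad \cV v=f(|u|^2)v+2f'(|u|^2)\Re(\bar uv)u .
\]

Let $f$ satisfy (ii), let $\omega>0$, and let $U\in H^1$ be a positive radial solution of
\begin{equation}\label{stat}
\Delta U-\omega U+f(U^2)U=0 .
\end{equation}
We set
\begin{gather*}
Z=\omega-f(U^2),\qquad Q=U^2f'(U^2),\\
L_-=-\Delta+Z,\qquad L_+=L_--2Q,\qquad \cL(p,q)=(L_-q,L_+p),
\end{gather*}
where $\cL$ acts on pairs of radial functions. The functions $Z-\omega$ and $Q$ have
compact support, and $L_-\ge0$ because $L_-U=0$. We write $L_0=P+\cV_0$ for the
operator $L$ at $u=U$. It couples only the modes $n$ and $-n$:
\begin{equation}\label{modes}
(L_0v)_{\pm n}=(\Delta-Z\pm n\lambda)v_{\pm n}+Q(v_n+v_{-n}).
\end{equation}
Both expressions vanish exactly when $(p,q)=(v_n+v_{-n},v_n-v_{-n})$ satisfies
$\cL(p,q)=n\lambda(p,q)$.

\begin{defn}
Let $K\ge3$ be an integer. The triple $(f,\omega,U)$ is \emph{$K$-admissible} if:
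\begin{description}
\item[(H1)] $U$ attains its maximum only at $0$, $\Delta U(0)<0$, and $L_+$ has no
radial kernel.
\item[(H2)] $\cL$ has a simple eigenvalue $\lambda_0\in(0,\omega/K)$ whose eigenvector
$(p_0,q_0)$ satisfies $p_0(0)\ne0$, and $n\lambda_0$ is not an eigenvalue for
$2\le n<K$.
\item[(H3)] For $\mu\ge K\lambda_0$, the only solution of
\begin{equation}\label{H3}
(\Delta-Z\pm\mu)\phi_\pm+Q(\phi_++\phi_-)=b\,\delta
\end{equation}
with $b\in\R$, $\phi_\pm\in L^1$ real and radial, and $\phi_+$ compactly supported, is
zero.
\end{description}
\end{defn}

We often integrate radial equations from the outside towards the origin. Suppose that
$\Delta\phi+\mu\phi=S$ for $r=|x|>0$, with $S\in L^1$, and that $\phi$ vanishes for
large $r$. For $k>0$, the quantity $e=(|\phi'|^2+k^2|\phi|^2)^{1/2}$ satisfies
$e'\ge-(\frac{N-1}r+\gamma')e-|S|$, where $\gamma'=|k^2-\mu|/2k$. Hence
\begin{equation}\label{ode}
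r^{N-1}\big(|\phi'|^2+k^2|\phi|^2\big)^{1/2}\le
\int_r^\infty e^{\gamma'(r'-r)}|S(r')|\,r'^{N-1}dr' .
\end{equation}
In particular $\phi\in W^{1,1}$, and as distributions on $\R^N$
\begin{equation}\label{flux}
(\Delta+\mu)\phi=S-b\,\delta,\qquad b=-|\mathbb S^{N-1}|\lim_{r\to0}r^{N-1}\phi'(r).
\end{equation}

\subsection{A heuristic argument}

This subsection explains the plan and is not used in the proofs.

The modes with $n\lambda>\omega$ oscillate at infinity. A localized solution of
(\ref{F}) must therefore satisfy one real condition for each large $n$, and these
conditions amount to one even function of $\tau$. A variation $g$ of the nonlinearity
is also one function of one variable.

Let $u$ oscillate around $U$ with small amplitude $a$. Near the origin
$|u|^2\simeq\rho_0+a\cos\tau-y$, up to a constant in front of $y$, with
$\rho_0=U(0)^2$. If $g$ is supported near $\rho_0$, then $g(|u|^2)u$ looks from outside
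like a point source, of strength proportional to
\[
\int_0^\infty g(\rho_0+a\cos\tau-y)\,y^{\nu-1}dy .
\]
This is an Abel transform of $g$, and it can be made equal to any even function of
$\tau$. Thus $g$ can be chosen to cancel the radiation.

The difficulty comes from the turning times $\tau=0,\pi$. There, $k$ derivatives in
$\cos\tau$ cost $2k$ derivatives in $\tau$, and Newton's method cannot absorb a factor
$2$. However, a wave of frequency $n$ crosses the soliton in a time of order
$n^{-1/2}$, so high frequencies created away from the turning times cannot reach them.
This reduces the factor to $4/3$. We shall pay it twice, and $(4/3)^2<2$.

\section{Preliminary results}

\subsection{Almost Gaussian solitons}

Let $f\in C^2$ satisfy (ii). We call $(f,\omega,U)$ \emph{$\eta$-Gaussian} if
\[
\sup_{|x|\le1/\eta}\big(|Z-|x|^2+N|+|Q-1|\big)<\eta,\qquad
\inf_{|x|\ge1/\eta}Z>1/\eta,\qquad \sup|Q|<2 .
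\]
We use the following criterion \cite{We,GSS}: the solitary wave is orbitally stable in
$H^1$, modulo phases and translations, if $L_+$ has exactly one negative eigenvalue,
its kernel is spanned by the $\partial_iU$, and $(L_+^{-1}U,U)_{L^2}<0$.

\begin{lemma}\label{gauss}
Given $K$, there is $\eta>0$ such that every $\eta$-Gaussian triple is $K$-admissible,
is orbitally stable, and satisfies $(L_+^{-1}U)(0)<0$.
\end{lemma}

\begin{proof}
\emph{Step 1. Problem (\ref{H3}) has only the zero solution if $\eta$ is small and
$\mu\ge\mu_0(N)$.}
For large $r$ we have $\phi_+=0$, and $\phi_-$ is a multiple of $G_{\sqrt{\omega+\mu}}$.
If the solution is not zero, we may assume that this multiple is positive. The functions
$p=\phi_-+\phi_+$ and $q=\phi_--\phi_+$ satisfy
\[
\Delta p=(Z-2Q)p+\mu q,\qquad \Delta q=Zq+\mu p\qquad(r>0).
\]
For $r\ge r_0:=\sqrt{N+5}$ all the coefficients are nonnegative. Integrating inwards,
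we see that $p$ and $q$ are positive and decreasing on $[r_0,\infty)$.

Let $\chi$ be a radial cutoff, equal to $1$ for $r\le r_0+1$ and to $0$ for
$r\ge r_0+2$. Put $\mathcal N=\|\chi\phi_+\|_{L^1}+\|\chi\phi_-\|_{L^1}>0$. By
monotonicity,
\[
\|[\Delta,\chi]\phi_\pm\|_{L^1}\le C(p+q)(r_0+1)\le C\mathcal N .
\]
Thus $(\Delta\pm\mu)(\chi\phi_\pm)=b\delta+S_\pm$ with $\|S_\pm\|_{L^1}\le C\mathcal N$,
where $C$ depends only on $N$. By (\ref{ode}) with $k=\sqrt\mu$ and (\ref{flux}), we get
$|b|\le C\mathcal N$ and $\|\chi\phi_+\|_{L^1}\le C\mu^{-1/2}\mathcal N$. Then
$\|\chi\phi_-\|_{L^1}\le C\mu^{-1}\mathcal N$, since $\|G_{\sqrt\mu}\|_{L^1}=1/\mu$. For
large $\mu$ this is a contradiction.

\emph{Step 2. The limit operators.}
Take any sequence of triples with $\eta\to0$, and put $H=-\Delta+|x|^2-N$. The
resolvents $(L_-+N+2)^{-1}$ send weakly convergent sequences of $L^2$ to sequences which
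are bounded in $H^1$ and tight, and the limits solve the equation for $H$. Hence these
resolvents converge in norm to the compact operator $(H+N+2)^{-1}$. Multiplication by
$Q$ is bounded and tends strongly to the identity. By a Neumann series, $L_+\to H-2$ and
$\cL\to\cL_\infty$ in the norm resolvent sense, where $\cL_\infty(p,q)=(Hq,(H-2)p)$.
Consequently eigenvalues, algebraic multiplicities and spectral projections converge
\cite[Chapter IV]{Ka}. By elliptic estimates, the eigenfunctions of simple eigenvalues
also converge in $C^1_{\rm loc}$.

In particular $U/U(0)\to e^{-|x|^2/2}$. The operator $H-2$ has the simple eigenvalue
$-2$, with this eigenfunction, and the eigenvalue $0$ with multiplicity $N$. The rest of
its spectrum lies in $[2,\infty)$. Since $L_+\partial_iU=0$, the operator $L_+$ has one
negative eigenvalue and its kernel is spanned by the $\partial_iU$. Also
$L_+^{-1}U/U(0)\to-\frac12e^{-|x|^2/2}$ in $L^2$ and locally uniformly. This gives the
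stability and the last assertion. It also gives (H1), because $U$ is decreasing near
$0$, where $Z<0$, and outside a fixed ball, where $Z>0$.

\emph{Step 3. The internal mode.}
The radial eigenvalues of $H$ are $4l$, $l\ge0$. They are simple, and their
eigenfunctions do not vanish at $0$. So the nonzero eigenvalues of $\cL_\infty$ are
simple and equal to $\pm\Lambda_l$, $l\ge1$, where
\[
\Lambda_l^2=4l(4l-2)=(4l-1)^2-1 .
\]
Fix $j$ such that $\Lambda_j>\mu_0$ and $\xi:=4j-1>K$. If $n\Lambda_j=\Lambda_l$ with
$2\le n<K$, then $(4l-1)^2=n^2\xi^2-n^2+1$. This number lies strictly between
$(n\xi-1)^2$ and $(n\xi)^2$, which is impossible. Let $\lambda_0$ be the eigenvalue of
$\cL$ which tends to $\Lambda_j$. It is real, because it is simple and $\cL$ is real.
Since $\omega>1/\eta$, (H2) holds for small $\eta$, and (H3) follows from Step 1.
\end{proof}

\begin{lemma}\label{exist}
For every $\eta>0$ there is an $\eta$-Gaussian triple with $U(0)=1$, where
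$f\in C^\infty$ satisfies (i), (ii) and $f'>0$ on $[1/2,2]$.
\end{lemma}

\begin{proof}
Let $\Theta$ be smooth, with $0\le\Theta'\le1$, $\Theta(y)=y$ for $y\le R$, and $\Theta$
constant for $y\ge R+1$. For large $R$, the operator $-\Delta+\Theta(|x|^2)$ has a
lowest eigenvalue $E_R\le N$. Let $U$ be its eigenfunction with $U(0)=1$, and put
$Z=\Theta-E_R$ and $\omega=\Theta(\infty)-E_R$. The function
$r^{N-1}U'=\int_0^rZU\,r'^{N-1}dr'$ first decreases and then increases to $0$. So $U$ is
a smooth function of $y\in[0,\infty)$ with negative derivative. The relation
$f(U^2)=\omega-Z$ defines a smooth nondecreasing function on $[0,1]$, vanishing near
$0$, which we extend as required. Then (\ref{stat}) holds and
\[
Q=r\,\Theta'(r^2)\,U/|U'| .
\]
As $R\to\infty$ we have $E_R\to N$, $U\to e^{-r^2/2}$ and $U'/r\to-e^{-r^2/2}$ locally
uniformly, hence $Q\to1$. Since $Z$ is nondecreasing, the maximum principle gives
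$|U'|\ge\sqrt Z\,U$ where $Z>0$. Therefore $0\le Q\le\sqrt2$ for $r^2\ge2(N+1)$. It
suffices to take $R$ large.
\end{proof}

\subsection{The linear equation with a point source}

From here until the end of the proof of Theorem \ref{main}, we fix a $K$-admissible
triple $(f_0,\omega,U)$ with $f_0\in C^\infty$. We normalize $2U(0)p_0(0)=1$ and set
\begin{equation}\label{gamma}
\rho_0=U(0)^2,\qquad \gamma^2=\omega-(K-\tfrac12)\lambda_0 .
\end{equation}
The frequency $\lambda$ is always close to $\lambda_0$, and all bounds are uniform in
$\lambda$. Thus $\omega-n\lambda>\gamma^2$ for $n<K$, and $\omega-n\lambda<\gamma^2$ for
$n\ge K$.

Let $\varpi(x)=(1+|x|^{1-N})e^{-\gamma|x|}$. We denote by $\cB$ the space of radial
functions with $\sup|\phi|/\varpi<\infty$, and we put $\cB_\delta=\cB\oplus\mathbb C\delta$.
Similarly, $X$ is the space of radial reversible functions with
\[
\|v\|_0=\sup_x\ \varpi(x)^{-1}\|v(\cdot,x)\|_{L^2(\T)}<\infty ,
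\]
and $X_\delta$ consists of the sums $v+b(\tau)\delta$ with $b\in L^2(\T)$ reversible.
Finally, $E$ is the space of real even functions in $L^2(\T)$. The norms of $X_\delta$
and $E$ are also written $\|\cdot\|_0$.

For $n<K$, the only solution $\phi\in\cB$ of $(\Delta+n\lambda-\omega)\phi=S\in\cB_\delta$
is $T_nS=-G_k*S$, with $k^2=\omega-n\lambda$. Here
$kG_k(x)\lesssim|x|^{1-N}e^{-\gamma''|x|}$ for a fixed $\gamma''>\gamma$.

For $n\ge K$ and $S\in\cB_\delta$, there is exactly one pair
$(T_nS,b_nS)\in\cB\times\mathbb C$ such that
\[
(\Delta+n\lambda-\omega)T_nS+(b_nS)\,\delta=S .
\]
Indeed, no nonzero solution of the homogeneous equation on $r>0$ is $O(e^{-\gamma r})$.
We have $T_n\delta=0$ and $b_n\delta=1$. For $S\in\cB$, existence follows by truncating
$S$ and using (\ref{ode}), (\ref{flux}) with $\mu=n\lambda-\omega$ and
$k=\max(|\mu|^{1/2},\gamma/2)$; this choice keeps $\gamma'$ below a constant smaller than
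$\gamma$.

In both cases the kernels have majorants independent of $n$:
\begin{equation}\label{major}
|T_nS|\le(1+|n|)^{-1/2}\,\cK|S|,\qquad |b_nS|\le\cK'|S|,
\end{equation}
where $\cK:\cB_\delta\to\cB$ and $\cK':\cB_\delta\to\mathbb C$ are bounded and have
positive kernels. By the Minkowski and Plancherel theorems, a Fourier multiplier in
$\tau$ with such a majorant is bounded on the corresponding spaces of $L^2(\T)$-valued
functions. Uniqueness gives the resolvent identities
\begin{equation}\label{resid}
T_{n+1}-T_n=-\lambda T_{n+1}T_n\quad(n\ne K-1),\qquad
b_{n+1}-b_n=-\lambda b_{n+1}T_n\quad(n\ge K).
\end{equation}
In the same way, $T_n$ and $b_n$ are norm continuous in $\lambda$.

\begin{lemma}\label{model}
The map $(v,e)\mapsto L_0v+e\delta$ has a bounded right inverse $X_\delta\to X\times E$.
\end{lemma}

\begin{proof}
Let $S$ be the datum, and put $\Sigma=S-\cV_0v$. Recall that $e_{-n}=e_n$. For $n\ge K$
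the equations of the modes $\pm n$ are equivalent to
\begin{equation}\label{system}
e_n=b_n\Sigma_n,\qquad v_n=T_n\Sigma_n,\qquad v_{-n}=T_{-n}(\Sigma_{-n}-e_n\delta).
\end{equation}
By (\ref{major}), the equations with $n\ge n_1$ define a contraction in $X$ if $n_1$ is
large. Finitely many pairs of modes remain. For these it is enough, by continuity, to
prove surjectivity at $\lambda=\lambda_0$.

Each of these problems, written by means of $T_{\pm n}$, has the form identity plus
compact. Indeed, $\cV_0$ has compact support, so $T_{\pm n}(\cV_0v)_{\pm n}$ is
$O(e^{-\gamma''r})$ at infinity and has derivative $O(r^{1-N})$, and Ascoli's theorem
applies. For $K\le n<n_1$, an element of the kernel has $v_n=0$ outside a ball, and it
vanishes by (H3). For $n=0$ and $2\le n<K$ we take $e_n=0$. An element of the kernel is
then smooth by elliptic regularity, and it vanishes by (H1) and (H2).

For $n=1$ and $e_1=0$, the kernel is spanned by
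\[
u^{(1)}=p_0\cos\tau-iq_0\sin\tau ,
\]
so the range has codimension one. The system (\ref{modes}) is symmetric, so the solvable
data are those orthogonal to $u^{(1)}$. The datum $\cos\tau\,\delta$ is not, since
$p_0(0)\ne0$. Hence we can solve the problem by choosing $e_1$.
\end{proof}

\begin{lemma}\label{approx}
There are polynomials in $a$, $u_a=U+au^{(1)}+\dots\in\cA$ and
$\lambda_a=\lambda_0+O(a)$, such that for $\lambda=\lambda_a$ and every $k$
\[
|\cF(u_a,f_0)|_k\lesssim a^K .
\]
\end{lemma}

\begin{proof}
This is the Lindstedt series. Put $u_a=U+\sum_{j=1}^{K-1}a^ju^{(j)}$ and
$\lambda_a=\lambda_0+\sum_{j=1}^{K-2}a^j\lambda^{(j)}$. At order $j$, $2\le j<K$, we must
solve, with $L_0$ taken at $\lambda_0$,
\[
L_0u^{(j)}+\lambda^{(j-1)}i\partial_\tau u^{(1)}=S^{(j)} .
\]
By induction, $S^{(j)}\in\cA$ is a known trigonometric polynomial of degree at most $j$.
The pairing of $i\partial_\tau u^{(1)}$ with $u^{(1)}$ is a nonzero multiple of
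$\int p_0q_0=\lambda_0^{-1}(L_-q_0,q_0)>0$. So we can choose $\lambda^{(j-1)}$ and solve
as in the previous proof, with no point source. The solution has degree at most $j$. It
is smooth, and $u^{(j)}_n=T_n(\cdots)$ gives the decay of its derivatives.
\end{proof}

From now on $a>0$ is small and $\lambda=\lambda_a$.

\subsection{Regularity in time}

For $M\ge1$ we put
\[
\eps=M^{-1/3},\qquad \vartheta(\tau)=(\sin^2\tau+\eps^2)^{1/2},\qquad
D=\frac1{M\vartheta}\,\partial_\tau ,
\]
and on $X$, $X_\delta$ and $E$ we use the norms
\[
\|v\|_k=\sum_{j\le k}\|D^jv\|_0\ \simeq\ \sum_{j\le k}\|(M\vartheta)^{-j}\partial_\tau^jv\|_0 .
\]
The equivalence holds because $|\partial_\tau^j\vartheta|\lesssim\vartheta^{1-j}$ and
$M\vartheta^2\ge1$. For the same reason, $\sin\tau$, $\vartheta$ and
$MD\cos\tau=-\sin\tau/\vartheta$ are bounded with all their $D$-derivatives. Hence
\begin{equation}\label{down}
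|\partial_c^j\phi|\le M^j\ \ (j\le k)\quad\Longrightarrow\quad
|D^k[\phi(\cos\tau)]|\lesssim1 .
\end{equation}
In the opposite direction we lose the factor $4/3$.

\begin{lemma}\label{up}
Let $M\ge8$, and let $|D^j\phi|\le1$ on $\T$ for $j\le2k+1$. If $\phi$ is even, then
$|\partial_c^k\phi|\lesssim M^{4k/3}$. If $\phi$ is odd, then
$|\partial_c^k(\phi/\sin\tau)|\lesssim M^{4k/3+1}$.
\end{lemma}

\begin{proof}
Where $|\sin\tau|\ge\eps$ we have $\partial_c=-M(\vartheta/\sin\tau)D$, so each
derivative costs $M$, and $1/|\sin\tau|\le M$. Where $|\sin\tau|\le\eps$ we have
$|\partial_\tau^j\phi|\lesssim(M\eps)^j=M^{2j/3}$. Near $\tau=0$, an odd function
$\phi_1$ satisfies $\phi_1(\tau)/\tau=\int_0^1\phi_1'(\theta\tau)d\theta$, and similarly
near $\pi$. So on these two intervals, dividing an odd function by $\sin\tau$ costs one
derivative in $\tau$, and applying $\partial_c$ to an even function costs two.
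\end{proof}

The next lemma shows that the linear equation loses nothing in the norms $\|\cdot\|_k$.

\begin{lemma}\label{reg}
Let $\widetilde\cV v=V_1v+V_2\bar v$, where $V_1,V_2$ are radial, reversible, and bounded
with their $D$-derivatives up to order $k$. If $(v,e)\in X\times E$ solves
$Pv+\widetilde\cV v+e\delta=S$ and $\|S\|_k<\infty$, then
\[
\|v\|_k+\|e\|_k\lesssim\|S\|_k+\|v\|_0+\|e\|_0 .
\]
\end{lemma}

\begin{proof}
The equations (\ref{system}) hold with $\Sigma=S-\widetilde\cV v$. By (\ref{major}), $e$
is as regular in $\tau$ as $\Sigma$, and $v$ has half a derivative more. By iteration
$\|v\|_k+\|e\|_k<\infty$.

Let $\Lambda$ be a large constant and $n_*=\Lambda\eps^{-2}$. Split $v$ and $e$ by a
smooth cutoff in $n/n_*$ into a low part, with $|n|\le2n_*$, and a high part, with
$|n|\ge n_*$. Since $n_*/(M\vartheta)\le\Lambda$, the low parts have norm $\|\cdot\|_k$
at most $C_\Lambda(\|v\|_0+\|e\|_0)$.

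Let $\mathbf T$ be the multiplier $T_n$ times the cutoff to the high positive, or high
negative, frequencies. By (\ref{major}) and (\ref{resid}), its $j$-th difference in $n$ is
a multiplier of norm $\lesssim n_*^{-(j+1)/2}\le\Lambda^{-1/2}\eps^j$. Put
$\varsigma=\sin\tau+i\eps$, so that $|\varsigma|=\vartheta$. The $j$-fold commutator
$\mathbf T^{(j)}$ of $\mathbf T$ with $\varsigma$ is a combination of $j$-th differences
composed with shifts in $n$. Therefore, for $l\le k$, the operator
\[
\varsigma^{-l}\,\mathbf T\,\varsigma^{l}=\sum_{j\le l}\binom lj\varsigma^{-j}\,\mathbf T^{(j)}
\]
has norm $\lesssim\Lambda^{-1/2}$; reversibility plays no role in this bound. As
$\mathbf T$ commutes with $\partial_\tau$, we get
$\|\mathbf T\Sigma\|_k\lesssim\Lambda^{-1/2}\|\Sigma\|_k$. The same argument applies to
$b_n$, without the factor $\Lambda^{-1/2}$. Since $e$ is real, its positive modes
determine the negative ones. Thus
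\begin{align*}
\|e\|_k&\le C\|\Sigma\|_k+C_\Lambda\|e\|_0,\\
\|v\|_k&\le C\Lambda^{-1/2}\big(\|\Sigma\|_k+\|e\|_k\big)+C_\Lambda\|v\|_0 ,
\end{align*}
with $C$ independent of $\Lambda$. Finally $\|\Sigma\|_k\lesssim\|S\|_k+\|v\|_k$, and we
take $\Lambda$ large.
\end{proof}

\subsection{Spherical shells and point sources}

Let $\mathcal J_a=[\rho_0-4a,\rho_0+4a]$. We consider pairs $(u,f)$, with $u\in\cA$ and
$f-f_0$ smooth and supported in $\mathcal J_a$, such that
\begin{equation}\label{AM}
|u-u_a|_k+|f-f_0|_k\le A_k\,a^2M^{(k-k_1)_+}\quad\text{for all }k,
\qquad A_k=1\ \text{ for }k\le k_1 .
\end{equation}
The integer $k_1=k_1(N)\ge3$ is fixed in Remark \ref{k1}. Constants may now depend on the
sequence $(A_k)$, but the smallness required of $a$ does not.

Put $\rho(\tau,y)=|u|^2$ and $m(\tau)=\rho(\tau,0)$. Then
\begin{equation}\label{m}
m=\rho_0+a\,c+O(a^2)\quad\text{in }C^{k_1},\text{ as a function of }c .
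\end{equation}
By (H1), $\rho$ takes values in $\mathcal J_a$ only for $y\lesssim a$, and there
$-\partial_y\rho\simeq1$. For $\rho_0-4a\le s\le m(\tau)$ we define $Y(\tau,s)\ge0$ by
\[
\rho(\tau,Y(\tau,s))=s .
\]
A function of $(\tau,y)$ or of $(\tau,s)$ is called \emph{regular} if it stays bounded
under any number of the derivatives $D$, $M^{-1}\partial_y$, $M^{-1}\partial_s$. By
(\ref{AM}), the derivatives of order $j\ge1$ of $\rho$ in $(c,y)$, and hence those of $Y$
in $(c,s)$, are $O(M^{j-1})$. By (\ref{down}), the following functions are regular:
\[
u,\quad \partial_y\rho,\quad\text{the coefficients of }\cV,\quad MDm,\quad MDY,\quad
\partial_\tau Y,\quad\partial_sY,\quad Y_1:=\frac{Y}{m-s}\simeq1 .
\]

\begin{lemma}\label{shell}
For every integer $J\ge N+1$ there are reversible functions $w_s(\tau,x)$, $R_s(\tau,x)$
and $\Phi(\tau,s)$ such that, for every continuous $g$ supported in $\mathcal J_a$,
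\begin{equation}\label{dec}
g(|u|^2)u=L\!\int\! g(s)w_s\,ds+\Big(\int\! g(s)(m-s)_+^{\nu-1}\Phi\,ds\Big)\delta
+\int\! g(s)R_s\,ds .
\end{equation}
The functions $w_s$ and $R_s$ are radial and vanish unless $s<m$ and $y\le Y$. Moreover:
\begin{enumerate}
\item[(a)] $\Phi$ is regular and vanishes for $m-s\ge C/M$. The function
$\kappa(\tau)=\Gamma(\nu)\Phi(\tau,m(\tau))$ does not depend on $M$ or $J$. It is regular
together with $\partial_\tau\kappa$, and $\|\kappa-\kappa_0\|_{C^1}\lesssim a$ for a
constant $\kappa_0>0$.
\item[(b)] $|w_s|\lesssim|x|^{1-N}$, and
$|D^i(M^{-1}\partial_s)^jR_s|\lesssim M^2|x|^{1-N}$ for $i+j<J$.
\item[(c)] If $w^1_s$ is the function obtained with $M=1$ and $J=N+1$, then
$|\partial_s^N(w_s-w_s^1)|\lesssim M^N|x|^{1-N}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use an expansion of Hadamard type inside each level sphere of $\rho$.

\emph{Step 1. The expansion.}
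Put $\xi=x/\sqrt Y$; in this proof $r=|\xi|$. We have $g(\rho)u=\int g(s)\Psi_s\,ds$,
where
\[
\Psi_s=Y^{-1}\sigma(\tau,s)\,\delta_{\{r=1\}},\qquad
\sigma=\frac{u}{2|\partial_y\rho|}(\tau,Y),
\]
and $\delta_{\{r=1\}}$ is the one-dimensional Dirac mass in $r$. For a function
$\alpha(\tau,s,\xi)$,
\begin{gather*}
L(Y^j\alpha)=Y^{j-1}\mathsf A_j\alpha+Y^j\mathsf B\alpha,\\
\mathsf A_j=\Delta_\xi+i\lambda(\partial_\tau Y)\big(j-\tfrac12r\partial_r\big),\qquad
\mathsf B=i\lambda\partial_\tau-\omega+\cV|_{y=Yr^2} .
\end{gather*}
We define $\alpha_j$ on $0<r\le1$ by the ordinary differential equations
\begin{align*}
\mathsf A_0\alpha_0&=0,& \alpha_0&=0,\quad\partial_r\alpha_0=-\sigma&&\text{at }r=1,\\
\mathsf A_{j+1}\alpha_{j+1}&=-\mathsf B\alpha_j,&
\alpha_{j+1}&=\partial_r\alpha_{j+1}=0&&\text{at }r=1,
\end{align*}
and extend them by zero to $r>1$. As in (\ref{flux}), put
$\beta_j=-|\mathbb S^{N-1}|\lim_{r\to0}r^{N-1}\partial_r\alpha_j$. Let
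\[
\zeta=M(Y-y)=MY(1-r^2),
\]
and let $\chi(\zeta)$ be a cutoff, equal to $1$ for $\zeta\le1/2$ and to $0$ for
$\zeta\ge1$. We set
\begin{gather*}
w_s=\chi(\zeta)\sum_{j\le J}Y^j\alpha_j,\qquad
\Phi=\chi(MY)\,Y_1^{\nu-1}\sum_{j\le J}Y^j\beta_j,\\
R_s=-\chi(\zeta)Y^J\mathsf B\alpha_J-[P,\chi(\zeta)]\sum_{j\le J}Y^j\alpha_j .
\end{gather*}
The jump of $\partial_r\alpha_0$ produces $\Psi_s$, and the Dirac mass at $\xi=0$ equals
$Y^\nu\delta$. Hence, at the times when $m(\tau)>s$,
\begin{equation}\label{one}
\Psi_s=Lw_s+(m-s)_+^{\nu-1}\Phi\,\delta+R_s .
\end{equation}
By Step 2, $\|w_s(\tau)\|_{L^1}\lesssim Y^\nu$. So the extension of $w_s$ by zero to the
other times creates no further term. All the terms of (\ref{one}) have mass
$O(Y^{\nu-1})$ for fixed $M$, which is integrable in $(\tau,s)$. Integration against $g$
gives (\ref{dec}).

\emph{Step 2. Bounds at fixed $\xi$.}
Let $\mathcal D$ be any product of the operators $D$, $M^{-1}\partial_s$ and
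$r(1-r)\partial_r$, in the variables $(\tau,s,r)$. We claim that, in the region
$\zeta\le1$,
\begin{equation}\label{alpha}
r^{N-1}|\mathcal D\alpha_j|\lesssim M^j(1-r)^{2j+1}.
\end{equation}
Since $MY(1-r)\le1$ there, the coefficients of $\cV|_{y=Yr^2}$ stay bounded under
$\mathcal D$. Also $\partial_\tau=M\vartheta D$. So $\mathsf B$ costs a factor $M$.

Now let $\mathsf A_j\alpha=S$ with zero Cauchy data at $r=1$, and suppose that
$r^{N-1}|S|\le(1-r)^l$. We have
\[
r^{N-1}|\alpha|\le\int_r^1r'^{N-1}|\alpha'|\,dr',\qquad
|(r^{N-1}\alpha')'|\lesssim r^{N-1}\big(|S|+|\alpha|+|\alpha'|\big).
\]
By Gronwall's lemma, $r^{N-1}|\alpha'|\lesssim(1-r)^{l+1}$ and
$r^{N-1}|\alpha|\lesssim(1-r)^{l+2}$. For $\alpha_0$ the same bounds hold with $l=-1$.
The derivatives $D$ and $M^{-1}\partial_s$ are estimated by differentiating the equation,
since $\sigma$ and $\partial_\tau Y$ are regular. Higher derivatives in $r$ are read off
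from the equation. This proves (\ref{alpha}) by induction on $j$. It also shows that
$M^{-j}\beta_j$ is regular where $MY\le1$, and hence that $\Phi$ is regular.

At $s=m$ only $\beta_0$ contributes to $\Phi$. Thus $\kappa$ is a fixed smooth function
of $u(\tau,0)$, $\partial_y\rho(\tau,0)$ and $m'(\tau)$. For $u=U$ we have
$\mathsf A_0=\Delta_\xi$ and $\beta_0=|\mathbb S^{N-1}|\sigma>0$. This proves (a).

\emph{Step 3. Bounds at fixed $x$.}
We have
\[
D\big|_{x}=D\big|_{\xi}-\frac{(MDY)(1+r)}{2\zeta}\ r(1-r)\partial_r ,
\]
and similarly for $M^{-1}\partial_s$. So each of these derivatives costs at most
$\zeta^{-1}$. Since $r^{1-N}\le|x|^{1-N}$, (\ref{alpha}) gives, at fixed $x$ and for
$0<\zeta\le1$,
\begin{equation}\label{euler}
|D^i(M^{-1}\partial_s)^l(Y^j\alpha_j)|\lesssim|x|^{1-N}\zeta^{\,j-i-l}.
\end{equation}
The same bound holds for $x\cdot\nabla(Y^j\alpha_j)$ and for
$M^{-1}Y^j\mathsf B\alpha_j$. In particular, for $x\ne0$, the extensions of these
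functions by zero are of class $C^{j-1}$ in $(\tau,s)$. The commutator is
\[
[P,\chi(\zeta)]=i\lambda M(\partial_\tau Y)\chi'+4M^2y\chi''-2NM\chi'
-4M\chi'\,x\cdot\nabla ,
\]
and it is supported where $1/2\le\zeta\le1$. This proves (b).

For $M=1$ the cutoff is identically $1$, because $Y\lesssim a$. Hence
\[
w_s-w_s^1=(\chi-1)\sum_{j\le N+1}Y^j\alpha_j+\chi\sum_{j=N+2}^JY^j\alpha_j .
\]
For the second sum we use (\ref{euler}). For the first we use (\ref{euler}) with $M=1$,
and the fact that $Y-y\ge1/(2M)$ on the support of $\chi-1$. This proves (c).
\end{proof}

We now choose $g$ so as to produce a given point source. Let $e\in E$ be smooth. By
(\ref{m}), the relation $F(m(\tau))=e(\tau)$ defines a smooth function $F$ on
$[m(\pi),m(0)]$. We extend it to a function supported in $[\rho_0-2a,\rho_0+2a]$. For this
we use an affine copy of one fixed extension operator, bounded in $L^1$ and in every $C^k$
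\cite[Chapter VI]{St}. Then $\|F\|_{L^1}\lesssim a\|e\|_0$. We put
\begin{equation}\label{ge}
g_e=\chi_a\,I^\nu\partial_s^NF,\qquad
I^\nu F(s)=\frac1{\Gamma(\nu)}\int_{-\infty}^s(s-s')^{\nu-1}F(s')\,ds' .
\end{equation}
Here $\chi_a$ is a cutoff at scale $a$, equal to $1$ for $|s-\rho_0|\le2a$ and to $0$ for
$|s-\rho_0|\ge3a$. Since $2\nu=N$, we have $I^\nu g_e=F$ for $s\le\rho_0+2a$.

\begin{cor}\label{control}
Let $w_e=\int g_e(s)w_s\,ds$. Then
\begin{equation}\label{dec2}
g_e(|u|^2)u=Lw_e+\kappa e\,\delta+\cQ e,
\end{equation}
where, with the convention $\|e\|_{-1}=0$,
\begin{equation}\label{Q}
\|\cQ e\|_k\lesssim\|e\|_{k-1}+aM^{N+2}\|e\|_0\qquad(0\le k\le J-N-1).
\end{equation}
If $w_e^1$ corresponds to $M=1$ and $J=N+1$, then $\|w_e-w_e^1\|_0\lesssim M^N\|e\|_0$.
\end{cor}

\begin{proof}
Write $\Phi(\tau,s)=\Phi(\tau,m)+(m-s)\Phi_1(\tau,s)$ in (\ref{dec}). The first term
gives $\kappa e\delta$. In the second we insert (\ref{ge}), exchange the integrals and
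integrate by parts $N$ times. We obtain $\delta$ multiplied by
\[
\int_{-\infty}^{m(\tau)}\Phi_2(\tau,s)F(s)\,ds,
\]
where
\[
\Phi_2=\frac{(-\partial_s)^N}{\Gamma(\nu)}\Big[(m-s)^N\int_0^1\theta^{\nu-1}(1-\theta)^\nu\,
\Phi_1\big(\tau,s+\theta(m-s)\big)\,d\theta\Big].
\]
There are no boundary terms, because the bracket vanishes to order $N$ at $s=m$. The
function $\Phi_2$ is a combination of averages of the functions
$(m-s)^j\partial_s^j\Phi_1$, $j\le N$. These are $M$ times regular functions: this is
clear for $m-s\le C/M$, and elsewhere $\Phi_1=-\Phi(\tau,m)/(m-s)$. So $M^{-1}\Phi_2$ is
regular. Now
\[
D\int_{-\infty}^m\Phi_2F\,ds=(Dm)\,\Phi_2(\tau,m)\,e+\int_{-\infty}^m(D\Phi_2)F\,ds,
\]
and the coefficient of $e$ is regular. Iterating, we bound the norm $\|\cdot\|_k$ of this
term by $C(\|e\|_{k-1}+M\|F\|_{L^1})$.

The last term of (\ref{dec}) equals $(-1)^N\int I^\nu F\ \partial_s^NR_s\,ds$. By Lemma
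\ref{shell}(b), its norm $\|\cdot\|_k$ is $\lesssim M^{N+2}\|F\|_{L^1}$. This proves
(\ref{Q}). The last assertion follows in the same way from Lemma \ref{shell}(c).
\end{proof}

\begin{rem}\label{k1}
Carry out this subsection with $M=1$ and $J=N+1$, and call $\cQ^1$ the resulting operator.
The estimate $\|\cQ^1e\|_0\lesssim a\|e\|_0$, and the cases of (\ref{euler}) used for
Lemma \ref{shell}(c), involve a number of derivatives of $u$ and $f$ which depends only on
$N$. We fix $k_1\ge3$ larger than this number. These estimates then hold for every pair
satisfying (\ref{AM}), whatever $M$ and $(A_k)$ are.
\end{rem}

\section{The final result}

\subsection{Solution of the linearized equation}

For $S\in\cA$ we put $[S]_k=\max_{j\le k}M^{-j}|S|_j$, and we set $d=4N+6$.

\begin{prop}\label{linear}
Let $a$ be small, let $M\ge a^{-60}$, and let $(u,f)$ satisfy (\ref{AM}). For every
$S\in\cA$ there are $v\in\cA$ and a smooth real function $g$, supported in
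$[\rho_0-3a,\rho_0+3a]$, such that
\[
Lv+g(|u|^2)u=S .
\]
For every $k$ there is $k'=k'(k,N)$ such that
\begin{equation}\label{tame}
|v|_k+|g|_k\lesssim M^{d+9k/5}\,[S]_{k'} .
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1. Existence.}
We look for $g=g_e$ and $v=\kappa v^1-w_e^1$. Write
$\kappa^{-1}L\kappa=P+\widetilde\cV$. By (\ref{dec2}), the equation becomes
\begin{equation}\label{low}
Pv^1+\widetilde\cV v^1+e\delta+\kappa^{-1}\cQ^1e=\kappa^{-1}S .
\end{equation}
By (\ref{AM}) and Lemma \ref{shell}(a), the coefficients of $\widetilde\cV-\cV_0$ are
$O(a)$, and those of $\widetilde\cV$ have bounded $D$-derivatives. By Remark \ref{k1},
$\cQ^1$ extends to an operator $E\to X_\delta$ of norm $O(a)$. Lemma \ref{model} and a
Neumann series give a solution $(v^1,e)\in X\times E$ of (\ref{low}), with
\[
\|v^1\|_0+\|e\|_0\lesssim\|S\|_0 .
\]

\emph{Step 2. Regularity of $e$.}
Given $k$, apply Corollary \ref{control} with the actual $M$ and with $J=N+k+1$. The maps
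$\cQ$ and $e\mapsto w_e-w_e^1$ extend to $E$ by continuity, and so does the identity
$L(w_e-w_e^1)=\cQ^1e-\cQ e$. Therefore $v^2=v^1+\kappa^{-1}(w_e-w_e^1)$ satisfies
\[
Pv^2+\widetilde\cV v^2+e\delta=\kappa^{-1}(S-\cQ e),\qquad
\|v^2\|_0\lesssim M^N\|S\|_0 .
\]
Lemma \ref{reg} and (\ref{Q}) give, successively for $j=1,\dots,k$,
\[
\|e\|_j\lesssim\|S\|_j+\|e\|_{j-1}+M^{N+2}\|S\|_0 .
\]
By (\ref{down}), $\|e\|_k\lesssim M^{N+2}[S]_k$. The function $e$ does not depend on $k$,
so it is smooth. Thus $g=g_e$ and $v=\kappa v^1-w_e^1$ are well defined and solve the
equation.

In the rest of the proof we omit the factor $[S]_{k'}$, where $k'$ is large in terms of the
number of derivatives being estimated. By the Sobolev inequality,
$|D^je|\lesssim M^{N+3}$. By Lemma \ref{up}, $|\partial_c^ke|\lesssim M^{N+3+4k/3}$. The
change of variable from $c$ to $s=m$ costs a further factor $1/a$ for each derivative,
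because $(m-\rho_0)/a$ has first derivative close to $1$ and $j$-th derivative
$O(M^{j-1})$. Put
\[
M_*=M^{27/20}\ge M^{4/3}/a,\qquad B=M^{N+3}M_*^N .
\]
Then (\ref{ge}) gives
\begin{equation}\label{gbound}
|g|_k\lesssim B\,M_*^k .
\end{equation}

\emph{Step 3. Regularity of $v$.}
We have $Lv=S'$, where $S'=S-g(|u|^2)u$ satisfies $|S'|_j\lesssim BM_*^j$. By Lemma
\ref{shell}(b), $\|v\|_0\lesssim B$. Let $D_*$ be the operator $D$ with $M_*$ in place of
$M$. Lemma \ref{reg}, applied with $M_*$ and with no point source, gives
$\|D_*^jv\|_0\lesssim B$.

Next we use
\begin{equation}\label{ell}
(\Delta-\omega)v=S'-i\lambda\partial_\tau v-\cV v .
\end{equation}
For $1\le l\le N-1$, convolution with $G_{\sqrt\omega}$ improves the bound
$(1+|x|^{-l})e^{-\gamma|x|}$ to $(1+|x|^{1-l})e^{-\gamma|x|}$. Each use of (\ref{ell})
costs a factor $M_*$. After $N-1$ steps and the Sobolev inequality in $\tau$, we have the
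case $l=0$ of
\begin{equation}\label{vz}
|D_*^j\partial_z^lv|\lesssim B\,M_*^{N+l}e^{-\gamma z}.
\end{equation}
By elliptic regularity $v$ is smooth. The general case of (\ref{vz}) follows from
(\ref{ell}) by induction on $l$. For $|x|\ge1$ we use interior estimates for the radial
equation, and for $|x|\le2$ we use the identity
\[
\partial_yv(\tau,y)=\frac14\int_0^1\theta^{\nu-1}(\Delta v)(\tau,\theta y)\,d\theta .
\]
In both regions $l+1$ derivatives of $v$ are controlled by $l$ derivatives of $v$ and
$\Delta v$.

Finally we apply Lemma \ref{up}, with $M_*$, to the real and imaginary parts of
$\partial_z^lv$. We get $|v|_k\lesssim BM_*^{N+1+4k/3}$. Since $M_*^{4/3}=M^{9/5}$ and
$BM_*^{N+1}\le M^d$, this and (\ref{gbound}) prove (\ref{tame}).
\end{proof}

\subsection{Construction of the breathers}

\begin{theorem}\label{main}
For every $N\ge1$ and $\ell\ge2$ there is $K=K(N,\ell)$ with the following property. Let
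$(f_0,\omega,U)$ be $K$-admissible, with $f_0\in C^\infty$. Then for every small $a>0$
there are $f\in C^\infty$ and $u\in\cA$ such that $\cF(u,f)=0$ with $\lambda=\lambda_a$,
$f=f_0$ outside $\mathcal J_a$, and
\[
|f-f_0|_\ell+|u-u_a|_\ell\le a^2 .
\]
In particular $|u(\tau,0)|^2=U(0)^2+a\cos\tau+O(a^2)$, and (\ref{br}) is a breather.
\end{theorem}

\begin{proof}
\emph{Step 1. The scheme.}
We use smoothing operators $\Pi_M$, $M\ge1/a$, with
\begin{equation}\label{smooth}
|\Pi_Mv|_k\lesssim M^k|v|_0,\qquad |v-\Pi_Mv|_j\lesssim M^{j-k}|v|_k\quad(j\le k).
\end{equation}
On $\cA$, we extend $e^{\gamma z}v_{\rm e}$ and $e^{\gamma z}v_{\rm o}$ to the plane and
convolve them, at scale $1/M$, with a real Schwartz kernel whose Fourier transform equals
$1$ near $0$. For a function $g$ supported in $[\rho_0-3a,\rho_0+3a]$ we convolve in the
same way, and then multiply by a cutoff at scale $a$ which equals $1$ on that interval and
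is supported in $\mathcal J_a$.

Fix an integer $A\ge\max\{20(2d+5),\,4(k_1+\ell+1)\}$, and put
\[
K=60A+1,\qquad M_0=a^{-60},\qquad M_{i+1}=M_i^{19/10}.
\]
We start from $(u^0,f^0)=(u_a,f_0)$. Given $(u^i,f^i)$, let $S_i=-\cF(u^i,f^i)$ and
$\epsilon_i=|S_i|_0$. Let $(v_i,g_i)$ be the pair given by Proposition \ref{linear} with
$M=M_i$ and $S=S_i$, and put
\[
u^{i+1}=u^i+\Pi_{M_{i+1}}v_i,\qquad f^{i+1}=f^i+\Pi_{M_{i+1}}g_i .
\]

\emph{Step 2. The induction.}
We show that, for small $a$,
\begin{equation}\label{ind}
\epsilon_i\le M_i^{-A},\qquad |v_j|_0+|g_j|_0\le M_j^{-A/2}\quad(j<i).
\end{equation}
For $i=0$ this follows from Lemma \ref{approx}. Assume it for some $i$. By (\ref{smooth}),
\begin{equation}\label{sum}
|u^i-u_a|_k+|f^i-f_0|_k\le C_k\sum_{j<i}M_{j+1}^{\,k-A/4}.
\end{equation}
Hence (\ref{AM}) holds with $M=M_i$ and with a sequence $(A_k)$ independent of $i$ and
$a$. Since $k_1\ge2$, it follows that $|S_i|_k\lesssim M_i^k$ for all $k$. Interpolation
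between $|S_i|_0$ and $|S_i|_{100k'}$ gives $[S_i]_{k'}\lesssim\epsilon_i^{0.99}$. Thus,
by (\ref{tame}),
\begin{equation}\label{step}
|v_i|_k+|g_i|_k\lesssim M_i^{d+9k/5}\epsilon_i^{0.99}.
\end{equation}
For $k=0$ this gives the second part of (\ref{ind}) with $j=i$.

Write $\Pi=\Pi_{M_{i+1}}$. By Taylor's formula,
\[
\epsilon_{i+1}\lesssim|v_i-\Pi v_i|_2+|g_i-\Pi g_i|_0+\big(|\Pi v_i|_0+|\Pi g_i|_1\big)^2 .
\]
By (\ref{smooth}) and (\ref{step}) we obtain, for every $k\ge2$,
\begin{equation}\label{rec}
\epsilon_{i+1}\le C_k\big(M_i^{\,d+4-k/10}+M_i^{2d+4}\epsilon_i^{1.98}\big).
\end{equation}
We have $2d+5-1.98A\le-1.92A$. Taking $k=20A+10(d+5)$ and $a$ small, we get
$\epsilon_{i+1}\le M_i^{-1.92A}\le M_{i+1}^{-A}$. This closes the induction.

\emph{Step 3. Conclusion.}
Suppose that $\epsilon_i\le M_i^{-A'}$ for all large $i$, where $A'\ge A$. Then
(\ref{rec}), with a larger $k$, gives
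$\epsilon_{i+1}\le M_i^{-1.92A'}\le M_{i+1}^{-1.01A'}$ for all large $i$. So $\epsilon_i$
decays faster than every power of $M_i$. By (\ref{step}) and (\ref{smooth}), $(u^i,f^i)$
converges in every norm $|\cdot|_k$ to a solution of $\cF(u,f)=0$. The estimate in the
statement follows from (\ref{sum}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo1}]
Take $K=K(N,2)$, then $\eta$ as in Lemma \ref{gauss}, and then the triple of Lemma
\ref{exist}. Theorem \ref{main} gives $f$ and a breather. For small $a$ the function $f$ is
still nondecreasing, because $f_0'>0$ on $[1/2,2]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo2}]
Take $K=K(N,\ell)$, then $\eta$ as in Lemma \ref{gauss}, and then the triple
$(f_0,\omega_*,U_*)$ of Lemma \ref{exist}. Consider pairs $(f,\omega)$ close to
$(f_0,\omega_*)$ in $C^2\times\R$, with $f=f_0$ outside $[1/2,2]$. Such functions $f$
satisfy (i) and (ii). By (H1), the implicit function theorem applies to the equation
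$U=G_{\sqrt\omega}*(f(U^2)U)$, in the space of continuous radial functions vanishing at
infinity. It gives a $C^1$ family of solutions $U_{f,\omega}$.

The sources $f(U^2)U$ are nonnegative and supported in a fixed ball. So the solutions are
positive and depend continuously on $(f,\omega)$ in $H^1$. In a small neighbourhood of
$(f_0,\omega_*)$ all these triples are $\eta$-Gaussian. By Lemma \ref{gauss} they are
$K$-admissible and orbitally stable, and
\[
\partial_\omega U_{f,\omega}(0)=-(L_+^{-1}U_{f,\omega})(0)>0 .
\]

Fix a strictly increasing sequence $\omega_j\to\omega_*$, with $\omega_1$ close to
$\omega_*$. We construct smooth functions $f_j$, $j\ge1$, by induction. Given $f_{j-1}$,
put $U_j=U_{f_{j-1},\omega_j}$ and $\rho_j=U_j(0)^2$. Theorem \ref{main}, applied to
$(f_{j-1},\omega_j,U_j)$ with an amplitude $a_j$, gives $f_j$ and a breather with profile
$u_j$. We take $a_j$ so small that:
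\begin{enumerate}
\item $|f_j-f_{j-1}|_\ell\le2^{-j}\eta'$, where $\eta'$ is a small constant which keeps us
in the above neighbourhood;
\item $\sup_\tau\|u_j(\tau)-U_j\|_{H^1}\le1/j$ and $|u_j|^2\le\rho_j+4a_j$;
\item $\rho_j+4a_j<U_{f_j,\omega_{j+1}}(0)^2=\rho_{j+1}$;
\item $\rho_j-4a_j>\rho_{j-1}+4a_{j-1}$, if $j\ge2$.
\end{enumerate}
Condition 3 can be met because $U_{f_{j-1},\omega_{j+1}}(0)>U_j(0)$. Condition 4 can be
met because condition 3 holds at the previous step.

The sequence $f_j$ converges in $C^\ell$ to a function $f$. By conditions 2 and 4, all the
changes after step $j$ take place above the range of $|u_j|^2$. Hence every $u_j$ gives a
breather for $f$. Moreover $U_j\to U:=U_{f,\omega_*}$ in $H^1$, and this solitary wave is
orbitally stable. The intervals on which the nonlinearity was changed accumulate only at
$U(0)^2$, so $f$ is smooth elsewhere.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
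Along a subsequence, $\psi(t_n)$ converges in $H^1$ to $e^{i\theta}u(\tau_0,\cdot)\ne0$.
We may also assume that the phases converge, and that each sequence $x_{j,n}$ either
converges or tends to infinity. At most one of them converges. Passing to the weak limit in
the decomposition, we find that $u(\tau_0,\cdot)$ is the initial datum of a solitary wave.
By uniqueness for the Cauchy problem, $\psi$ is a solitary wave. Its modulus is periodic in
time, so its velocity is zero and $|\psi(t,0)|$ is constant. This is a contradiction.
\end{proof}

\end{document}
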